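\documentclass[10pt]{amsart}
\usepackage{amssymb, amsthm, amsmath}

\newtheorem{prop}{Proposition}
\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{defn}{Definition}
\newtheorem{example}{Example}

\newcommand\C{{\mathbb C}}
\newcommand\R{{\mathbb R}}
\newcommand\Z{{\mathbb Z}}
\newcommand\bP{{\mathbb P}}
\newcommand\cN{{\mathcal N}}
\newcommand\cU{{\mathcal U}}
\newcommand\cE{{\mathcal E}}
\newcommand\cS{{\mathcal S}}
\newcommand\la{\lambda}
\newcommand\La{\Lambda}
\newcommand\Om{\Omega}
\newcommand\ep{\varepsilon}
\newcommand\one{{\mathbf 1}}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\gap}{gap}
\DeclareMathOperator{\wid}{wd}

\begin{document}

\title{Real linear spaces on complete intersections}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove that asymptotically all of the $r$-planes on a complete
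intersection can be real, when $r$ is fixed, the degrees of the
equations are bounded, and the dimension grows. The proportion of
non-real planes is bounded by a negative power of the dimension. The
same holds for linear sections of Fano schemes of positive dimension.
The proof combines degenerations to chains of Richardson varieties with
estimates for a random walk on partitions.
\end{abstract}

\maketitle

\setcounter{section}{-1}

\section{Introduction}

Fix a positive integer $r$, set $k:=r+1$, and let $G$ be the
Grassmannian of $r$-planes in $\bP^n$. For an $r$-plane, lying on a
hypersurface of degree $d$ imposes $N_d:=\binom{d+r}{r}$ conditions.
Suppose that ${\bf d}=(d_1,\ldots,d_\ell)$ is a sequence of integers
$d_i\geq 2$ such that
\[
e:=k(n-r)-N_{d_1}-\cdots-N_{d_\ell}\geq 0.
\]
Choose general hypersurfaces of degrees $d_1,\ldots,d_\ell$ and $e$
general linear subspaces of dimension $n-r-1$. The $r$-planes which lie
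on all of the hypersurfaces and meet all of the subspaces form a finite
reduced scheme. Its degree $\cN_\C(r,n,{\bf d})$ is the Pl\"ucker degree
of the Fano scheme of the complete intersection, and was computed by
Debarre and Manivel \cite{DM1}. When $e=0$, we are counting all the
$r$-planes on the complete intersection; this is called a {\em Fano
problem} \cite{HK}. The $27$ lines on a cubic surface and the $2875$
lines on a quintic threefold are the best known examples.

In 1984, Fulton \cite[p.\ 55]{F} asked how many solutions of an
enumerative problem can be real. For the Schubert calculus on $G$, the
answer is that all of them can. This was shown by Sottile \cite{So1} for
special Schubert conditions and by Vakil \cite{V} in general, and Mukhin,
Tarasov, and Varchenko \cite{MTV} proved that real osculating flags
always give such an instance. Sottile \cite[\S 3]{So2} raised the
question for lines and other curves on hypersurfaces. It has been known
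since Schl\"afli that all $27$ lines on a cubic surface can be real, and
the question for lines on the quintic threefold was answered recently,
by a certified computation \cite{Q}. For the corresponding question in
higher degree, see \cite{ABM}.

The general results on real Fano problems go in a different direction.
Debarre and Manivel \cite{DM2}, Finashin and Kharlamov \cite{FK1, FK2},
and Okonek and Teleman \cite{OT} found lower bounds which hold for every
general real instance, when the degrees are odd. Basu, Lerario,
Lundberg, and Peterson \cite{BLLP} studied the expected number of real
lines on a random hypersurface. On a logarithmic scale, the numbers in
\cite{FK1, FK2, OT, BLLP} are only a fraction of the complex count.

\begin{defn}
Let $\cN_\R(r,n,{\bf d})$ be the largest number of real solutions of the
above problem, over all choices of real hypersurfaces and real subspaces
for which the scheme of solutions is finite and reduced.
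\end{defn}

Our main result determines $\cN_\R(r,n,{\bf d})$ asymptotically, for
planes of any dimension.

\begin{thm}
\label{mainthm}
For every $r\geq 1$ and $D\geq 2$, there is a constant $C=C(r,D)$ such
that
\[
\bigl(1-C\,n^{-1/(480D)}\bigr)\,\cN_\C(r,n,{\bf d})\ \leq\
\cN_\R(r,n,{\bf d})\ \leq\ \cN_\C(r,n,{\bf d})
\]
for all $n$ and all ${\bf d}$ with $e\geq 0$ and $2\leq d_i\leq D$ for
each $i$.
\end{thm}

The two extreme cases $e=0$ and $\ell=1$ read as follows.

\begin{cor}
\label{maincor}
{\em (a)} In the Fano problems for $r$-planes on complete intersections
of hypersurfaces of degree at most $D$ in $\bP^n$, the largest possible
proportion of real solutions tends to $1$ as $n\to\infty$, uniformly in
the degrees.

\smallskip
\noindent
{\em (b)} For fixed $r$ and $d$, there are real hypersurfaces of degree
$d$ in $\bP^n$ whose Fano scheme of $r$-planes has a transverse
zero-dimensional real linear section in which the proportion of real
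points tends to $1$ as $n\to\infty$.
\end{cor}

For example, almost all of the planes on an intersection of $3m$ cubics
in $\bP^{10m+2}$ can be real when $m$ is large. Simple real solutions
survive small perturbations, so the complete intersections may always be
taken to be smooth. We stress that the theorem is asymptotic. We do not
prove that $\cN_\R=\cN_\C$, and the bound on the degrees excludes the
Fano problems on a single hypersurface of growing degree.

We now describe the proof. By moving the conditions with a one-parameter
group, one at a time, we sort the solutions according to chains of
partitions which grow from the empty diagram to the $k\times(n-r)$
rectangle. This step follows the method of \cite{So1} and the Schubert
induction of \cite{V}. It reduces the problem to intersecting a single
condition with many Richardson varieties at once. For a quadric, all of
these intersections can be made real by the theorem of \cite{MTV}. For a
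hypersurface of higher degree, we make them real when the rows of the
partition have very different lengths. Here we use a toric deformation
of the kind introduced by Viro and Sturmfels \cite{St}.

The rows of a typical chain separate quickly and stay apart. However,
every chain begins and ends with $k$ equal rows, so we need a supply of
quadrics at both ends, and the problem may have none. We create them by
degenerating {\em many} equations so that they acquire the {\em same}
quadratic factor. Degenerations of one hypersurface to a reducible one
were used to count lines by Katz \cite{Ka} and Wu \cite{W}. When the
factor is shared, nearly all of the planes specialize into the quadric,
and the residual conditions no longer involve it. They can therefore be
imposed in the middle of the chain, where the rows are far apart.

Section \ref{prelim} contains the reduction to Richardson varieties and
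the case of quadrics. Hypersurfaces of any degree are treated in Section
\ref{hyper}, and the common quadratic factor in Section \ref{common}.
In Section \ref{est} we estimate the weight of the chains which have to
be discarded. These ingredients are assembled in Section \ref{pf}.

\section{Preliminary results}
\label{prelim}

\subsection{Schubert cells}

Let $V$ be a real vector space with basis $e_0,\ldots,e_n$. We regard
$G$ as the variety of $k$-dimensional subspaces $\La$ of $V$, with
tautological subbundle $\cS$. All partitions $\la$ have at most $k$
parts. Put $\delta:=(k-1,\ldots,1,0)$ and
\[
p_i=p_i(\la):=\la_i+k-i, \qquad
\gap(\la):=\min_{i<k}\,(p_i-p_{i+1}), \qquad \wid(\la):=p_1-p_k.
\]
Let $\la_0$ be the $k\times (n-r)$ rectangle, and set
$\la^\vee:=(n-r-\la_k,\ldots,n-r-\la_1)$.

For $\la\subset\la_0$, the Schubert cell $\Om_\la$ consists of the
subspaces with a basis whose first nonzero coordinates are in positions
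$p_1,\ldots,p_k$. The opposite cell $\Om^\la$ is defined in the same
way, using the last nonzero coordinates. For $\la\subset\mu$, the open
Richardson variety $\Om_\la^\mu:=\Om_\la\cap\Om^\mu$ is smooth of
dimension $|\mu|-|\la|$. The {\em reversal} $e_j\mapsto e_{n-j}$ maps
$\Om_\la^\mu$ onto $\Om_{\mu^\vee}^{\la^\vee}$.

Suppose that $\mu=\la+\nu$. We call the intervals $[p_i,p_i+\nu_i]$ the
{\em windows} of $(\la,\mu)$. If the windows are pairwise disjoint, then
\begin{equation}
\label{split}
\Om_\la^\mu=\{\,\langle w_1,\ldots,w_k\rangle\,\},
\end{equation}
where $w_i$ runs, up to scale, over the vectors supported in the $i$-th
window which have nonzero coordinates at both of its ends. Indeed, any
$\La\in\Om_\la^\mu$ has a subspace of dimension $i$ supported in
positions $\geq p_i$ and a subspace of dimension $k+1-i$ supported in
positions $\leq p_i+\nu_i$, and these two meet. Thus $\Om_\la^\mu$ is
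open in $\bP^{\nu_1}\times\cdots\times\bP^{\nu_k}$. We denote by
$y_1,\ldots,y_k$ the basis of $\La^*$ dual to $w_1,\ldots,w_k$.

Let $x=(x_1,\ldots,x_k)$ be the Chern roots of $\cS^*$, so that the Schur
polynomial $s_\la(x)$ represents the closure of $\Om_\la$. Let $I_d$ be
the set of sequences $\iota=(\iota_1\leq\cdots\leq\iota_d)$ with entries
in $[1,k]$, and define
\[
P_1:=x_1+\cdots+x_k \quad \text{and} \quad
P_d:=\prod_{\iota\in I_d}(x_{\iota_1}+\cdots+x_{\iota_d})
\quad \text{for } d\geq 2.
\]
We say that meeting a subspace of dimension $n-r-1$ is a condition of
{\em type $1$}, and that lying on a hypersurface of degree $d\geq 2$ is
a condition of {\em type $d$}. These conditions are the zero loci of
sections of $\det\cS^*$ and $\Sym^d\cS^*$, respectively, and a general
condition of type $d$ has class $P_d$. As these classes are effective for
all $n$, each $P_d$ is a nonnegative combination of Schur polynomials.
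We have $P_2=2^ks_{(k,k-1,\ldots,1)}$, by \cite[I.3, Ex.\ 7]{M}.

Define integers $m_d(\la,\mu)\geq 0$ by $s_\la P_d=\sum_\mu
m_d(\la,\mu)\,s_\mu$. Write $[x^\nu]F$ for the coefficient of $x^\nu$
in $F$. The Littlewood-Richardson rule implies that
\begin{equation}
\label{LR}
m_d(\la,\la+\nu)\leq [x^\nu]P_d.
\end{equation}
If $\gap(\la)>\deg P_d$, then equality holds, by the formula for $s_\la$
as a quotient of alternants.

\subsection{Chains of Richardson varieties}

We will need conditions which involve auxiliary unknowns.

\begin{defn}
A {\em system} is a real morphism $\phi:\cU\to\cE$ over $G$, not
necessarily linear, between the total spaces of two $\GL(V)$-equivariant
vector bundles. If $\Om\subset G$ is a smooth locally closed real
subvariety, a {\em simple solution} of $\phi$ on $\Om$ is a point of
$\cU|_\Om$ at which $\phi$ vanishes and its Jacobian matrix is square
and invertible. We let $\#(\phi,\Om)$ be the number of real simple
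solutions.
\end{defn}

A condition of type $d$ is a system with $\cU=0$. The group $\GL(V)$ acts
on systems by translation. We write $\phi\oplus\psi$ for the system
which imposes both $\phi$ and $\psi$, each with its own auxiliary
unknowns.

The implicit function theorem will be used repeatedly, in the following
form. If a square system of real equations depends regularly on a
parameter $t$, then each real simple solution at $t=0$ is the limit of
real simple solutions as $t\to 0$. We say that the solution {\em
deforms}. Only finitely many solutions are involved at any time, so one
small $t>0$ serves for all of them.

\begin{lemma}
\label{chains}
Given systems $\phi_1,\ldots,\phi_s$, there are real translates
$\phi'_j$ of the $\phi_j$ such that
\[
\#(\phi'_1\oplus\cdots\oplus\phi'_s,\,G)\ \geq\
\sum\ \prod_{j=1}^s\#\bigl(\phi_j,\,\Om_{\la^{j-1}}^{\la^j}\bigr),
\]
summed over all chains of partitions
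$\emptyset=\la^0\subset\la^1\subset\cdots\subset\la^s=\la_0$.
\end{lemma}
\begin{proof}
Define $\chi(t)\in\GL(V)$ by $\chi(t)e_j=t^{-j}e_j$. The cell
$\Om_\emptyset$ is open in $G$ and $\Om_{\la_0}$ is a point. By
induction, it suffices to show that for any systems $\phi$ and $\psi$,
any $\la$, and all small $t>0$, we have
\begin{equation}
\label{glue}
\#(\chi(t)\phi\oplus\psi,\,\Om_\la)\ \geq\
\sum_\mu\#(\phi,\Om_\la^\mu)\cdot\#(\psi,\Om_\mu).
\end{equation}

The cells $\Om_\la$ are the orbits of the group $U$ of unipotent
transformations which add to each $e_j$ a combination of the $e_l$ with
$l>j$. Let $o_\mu$ be the point $\Om_\mu^\mu$. There is a closed subgroup
$U_\mu\subset U$ such that $g\mapsto g\,o_\mu$ is an isomorphism
$U_\mu\to\Om_\mu$, and $(g,w)\mapsto gw$ is an open embedding
$U_\mu\times\Om^\mu\to G$ (cf.\ \cite[Lemma A.4]{KL}). Since $\Om_\la$
is stable under $U$, for $t\neq 0$ the map
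\[
U_\mu\times\Om_\la^\mu\to\Om_\la, \qquad (g,w)\mapsto g\,\chi(t)\,w
\]
is an open embedding. In these coordinates, the system
$\chi(t)\phi\oplus\psi$ imposes $\phi$ over the point
$\chi(t)^{-1}g\chi(t)w$ and $\psi$ over the point $g\chi(t)w$. Both
points depend regularly on $t$ at $t=0$, where they become $w$ and
$g\,o_\mu$, respectively. Hence at $t=0$ the equations separate into
$\phi$ on $\Om_\la^\mu$ and $\psi$ on $\Om_\mu$, and every pair of real
simple solutions deforms. The resulting subspaces converge to points of
$\Om_\mu$, so different $\mu$ give different solutions. This proves
(\ref{glue}).
\end{proof}

\subsection{Conditions of type $1$ and $2$}

We use the theorem of Mukhin, Tarasov, and Varchenko \cite{MTV}. It
states that Schubert cells whose codimensions add up to $\dim G$, taken
with respect to the flags osculating a rational normal curve at distinct
real points, meet transversally in real points, and that the number of
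these points is the intersection number of the Schubert classes. The
flags which define $\Om_\la$ and $\Om^\mu$ osculate the standard
rational normal curve at $0$ and $\infty$.

\begin{prop}
\label{easy}
Let $d\in\{1,2\}$ and $n\geq 2k-1$. There is a real condition $\phi$ of
type $d$ such that $\#(\phi,\Om_\la^\mu)\geq m_d(\la,\mu)$ for all
$\la\subset\mu\subset\la_0$.
\end{prop}
\begin{proof}
Let $H$ be the osculating flag at a third real point. For $d=1$, take
the Schubert divisor of $H$.

For $d=2$, let $a_1,b_1,a_2,b_2,\ldots$ be linear forms whose successive
vanishing defines $H$. The Schubert cell $Z(H)$ for the partition
$(k,\ldots,1)$ is described as follows. The forms $b_1,\ldots,b_k$
restrict to a basis of $\La^*$, and if we write
$a_j|_\La=\sum_iA_{ji}\,b_i|_\La$, then $A_{ji}=0$ for all $i\geq j$.

Given $\eta>0$ and a choice of $k$ signs, put $a'_j:=a_j\pm\eta b_j$ and
$b'_j:=a_j\mp\eta b_j$ for $j\leq k$. Replacing $a_j,b_j$ by $a'_j,b'_j$
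defines $2^k$ flags $H'$, each of which tends to $H$ as $\eta\to 0$. Fix
$\eta$ so small that each $Z(H')$ meets each $\Om_\la^\mu$ of dimension
$N_2$ transversally in at least $2^{-k}m_2(\la,\mu)$ real points. The
$2^k$ cells $Z(H')$ are pairwise disjoint, as one sees by considering
the first index where the signs differ.

Let $\phi$ be the condition given by the quadric
\[
Q:=\sum_{j=1}^kt^j(a_j^2-\eta^2b_j^2)=\sum_{j=1}^kt^ja'_jb'_j.
\]
Near $Z(H')$, write $a'_j|_\La=\sum_iA_{ji}\,b'_i|_\La$. Then $Q|_\La=0$
is equivalent to
\[
A_{jj}=0 \quad\text{and}\quad A_{ji}+t^{i-j}A_{ij}=0 \ \text{ for } i>j.
\]
At $t=0$ these are the equations of $Z(H')$, so all of the above
intersection points deform.
\end{proof}

\section{Hypersurfaces and separated partitions}
\label{hyper}

On a single variety of the form (\ref{split}), one can choose a form of
degree $d$ so that each of the $N_d$ equations is a product of linear
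factors. Lemma \ref{chains} requires one form which works for many
overlapping sets of windows at the same time. The next result provides
it. Set $C_d:=2(dN_d+1)(dN_d)^2$.

\begin{prop}
\label{forms}
Let $d\geq 2$ and $\rho\geq 2$ be integers. There is a real condition
$\phi$ of type $d$ such that $\#(\phi,\Om_\la^\mu)\geq m_d(\la,\mu)$ for
all $\la\subset\mu\subset\la_0$ with
\begin{equation}
\label{hyp}
\gap(\la)>C_d\,\rho^{2d} \quad \text{and} \quad
\wid(\la)\leq(\rho-1)\gap(\la).
\end{equation}
\end{prop}
\begin{proof}
For $a\in\Z^d$, define
\[
S(a):=\sum_{l=1}^d\rho^la_l \quad \text{and} \quad
W(a):=S(a)^2+L\sum_{l=1}^dl\,a_l,
\]
where $L$ is an integer which is large in terms of $n$, $d$, and $\rho$.
Let $X_0,\ldots,X_n$ be the coordinates on $V$. We will show that the
form
\[
f:=\sum_{n\geq a_1\geq\cdots\geq a_d\geq 0}t^{W(a)}X_{a_1}\cdots X_{a_d}
\]
has the required property for small $t>0$.

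Write $N:=N_d$ and $g:=\gap(\la)$, and let $\mu=\la+\nu$ with $|\nu|=N$.
Since $g>N$, the windows are disjoint. For $\iota\in I_d$, put
$p_\iota:=(p_{\iota_1},\ldots,p_{\iota_d})$. The coefficient $f_\iota$ of
$y_{\iota_1}\cdots y_{\iota_d}$ in $f|_\La$ is the sum of the terms
indexed by the weakly decreasing vectors $a=p_\iota+z$ with $0\leq
z_l\leq\nu_{\iota_l}$. For these we have
\begin{equation}
\label{taylor}
W(p_\iota+z)=W(p_\iota)+\sum_{l=1}^d\theta_{\iota,l}\,z_l+S(z)^2,
\qquad \theta_{\iota,l}:=2\rho^lS(p_\iota)+Ll,
\end{equation}
and $0\leq S(z)^2\leq E:=(dN\rho^d)^2$. Note that $g>2(dN+1)E$.

We claim that the $dN$ integers $\theta_{\iota,l}$ differ pairwise by at
least $g$. As $L$ is large, we have
$\theta_{\iota',l'}\geq\theta_{\iota,l}+g$ whenever $l'>l$. If
$\iota\neq\iota'$ and $j$ is the last place where they differ, then
(\ref{hyp}) gives
\[
|S(p_\iota)-S(p_{\iota'})|\ \geq\ \rho^jg-(\rho-1)g\sum_{l<j}\rho^l
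\ =\ \rho g.
\]
The claim follows.

A {\em selection} is a function $l:I_d\to[1,d]$ such that for each $i$,
exactly $\nu_i$ sequences $\iota$ satisfy $\iota_{l(\iota)}=i$. There
are $[x^\nu]P_d$ selections. By (\ref{LR}), it suffices to attach a
different real simple solution to each of them.

Fix a selection. For each $i$, list the numbers
$\theta_{\iota,l(\iota)}$ with $\iota_{l(\iota)}=i$ in decreasing order
as $\zeta_{i1}>\cdots>\zeta_{i\nu_i}$. This gives a bijection
$\iota\leftrightarrow(i,j)$ between $I_d$ and the pairs with $1\leq
j\leq\nu_i$. Let $\omega_i(b):=-\sum_{j\leq b}\zeta_{ij}$ for $0\leq
b\leq\nu_i$.

If $\theta$ is one of the $\theta_{\iota,l}$, the function $b\mapsto
\theta b+\omega_i(b)$ has increasing increments $\theta-\zeta_{ib}$. When
$\theta=\zeta_{ij}$, it attains its minimum at $b=j-1$ and $b=j$.
Otherwise it does so only at $b=\#\{j\ |\ \zeta_{ij}>\theta\}$. All other
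values exceed the minimum by at least $g$. It follows that for
$\iota\leftrightarrow(i,j)$, the function
\begin{equation}
\label{ideal}
z\ \mapsto\ \sum_{l=1}^d\bigl(\theta_{\iota,l}\,z_l+
\omega_{\iota_l}(z_l)\bigr)
\end{equation}
attains its minimum at exactly two vectors $z^-$ and $z^+$, with a margin
of at least $g$. These vectors differ only in the place $l(\iota)$,
where their entries are $j-1$ and $j$. Since $\theta_{\iota,l}$
increases with $l$, both $p_\iota+z^-$ and $p_\iota+z^+$ are weakly
decreasing, so they index terms of $f_\iota$.

To account for the last term in (\ref{taylor}), put
\[
\zeta'_{ij}:=\zeta_{ij}+S(z^+)^2-S(z^-)^2 \quad \text{and} \quad
\omega'_i(b):=-\sum_{j\leq b}\zeta'_{ij}.
\]
Introduce nonzero coordinates $\xi_{ij}$ on an open subset of
$\Om_\la^\mu$ by setting
\[
w_i:=\sum_{b=0}^{\nu_i}t^{\omega'_i(b)}\,\xi_{i1}\cdots\xi_{ib}\,
e_{p_i+b}.
\]
Apart from the constant $W(p_\iota)$, the exponent of $t$ in the term of
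$f_\iota$ indexed by $z$ differs from (\ref{ideal}) by at most
$(dN+1)E<g/2$. The exponents for $z^-$ and $z^+$ are equal, by the
definition of $\zeta'_{ij}$. Therefore these two terms dominate all the
others. After division by the term indexed by $z^-$, the equation
$f_\iota=0$ becomes
\[
1+\xi_{ij}+O(t)=0.
\]
At $t=0$ we obtain the simple solution with all $\xi_{ij}=-1$, and it
deforms.

The ratios of consecutive coordinates of the $w_i$ have orders
$-\zeta'_{ij}$ in $t$. Since $|\zeta'_{ij}-\zeta_{ij}|\leq E<g/2$, these
orders determine the numbers $\zeta_{ij}$, and hence the selection. Thus
different selections give different solutions for small $t$.
\end{proof}

\section{Extracting a common quadric}
\label{common}

In this section we fix $d\geq 3$ and $T\geq 1$, and write $N:=N_d$ and
$M:=N_2$.

\begin{defn}
Let $g_1,\ldots,g_T$ and $h_1,\ldots,h_T$ be real forms on $V$ of degrees
$d-2$ and $d$, respectively. The associated {\em residual system} has an
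auxiliary unknown $u\in\Sym^2\La^*$ and the equations
\[
u\cdot g_j|_\La+h_j|_\La=0, \qquad 1\leq j\leq T.
\]
\end{defn}

A translate of a residual system is again a residual system. The next
lemma allows us to trade $T$ conditions of type $d$ for one quadric and
one residual system, which may be chosen independently of each other.

\begin{lemma}
\label{trade}
Let $\phi$ be a real condition of type $2$, let $\phi'$ be a residual
system, and let $\psi$ be any system. There are real conditions
$\phi_1,\ldots,\phi_T$ of type $d$ such that
\[
\#(\phi_1\oplus\cdots\oplus\phi_T\oplus\psi,\,G)\ \geq\
\#(\phi\oplus\phi'\oplus\psi,\,G).
\]
\end{lemma}
\begin{proof}
Let $Q$ be the quadric which defines $\phi$, and replace the equation
$Q|_\La=0$ by $Q|_\La=tu$. Every real simple solution deforms. For $t\neq
0$, the new equation eliminates $u$, and the residual equations become
$(Qg_j+th_j)|_\La=0$ for $1\leq j\leq T$.
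\end{proof}

Number the pairs in $I_2$ as $c=1,\ldots,M$, in lexicographic order. We
identify the pair $c=(i,i')$ with the sequence $(1,\ldots,1,i,i')$ in
$I_d$. In this way the grid $[1,T]\times[1,M]$ becomes a subset of
$[1,T]\times I_d$. A {\em staircase} $\sigma$ is a lattice path in this
grid from $(1,1)$ to $(J,M)$, for some $J=J(\sigma)\leq T$, in which each
step increases one coordinate by $1$. It contains $J+M-1$ points. (Such
paths index the standard triangulation of a product of two simplices;
see \cite[Ch.\ 7]{GKZ}.) Define
\[
R_T(x):=\sum_\sigma\,\bigl((d-2)x_1\bigr)^{J(\sigma)-1}
\prod_{(j,\iota)\notin\sigma}(x_{\iota_1}+\cdots+x_{\iota_d}),
\]
where the sum is over all staircases and $(j,\iota)$ runs over
$[1,T]\times I_d$. This polynomial is homogeneous of degree $TN-M$ and
has nonnegative coefficients, but is not symmetric.

Let $\one:=(1,\ldots,1)$. Since $P_d(\one)=d^N$ and $P_2(\one)=2^M$, we
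have
\begin{equation}
\label{piT}
\pi_T:=\frac{P_2(\one)R_T(\one)}{P_d(\one)^T}=
\sum_{J=1}^T\binom{J+M-2}{M-1}\Bigl(1-\frac{2}{d}\Bigr)^{J-1}
\Bigl(\frac{2}{d}\Bigr)^M.
\end{equation}
The sum over all $J\geq 1$ equals $1$, by the binomial series. Hence
$\pi_T\leq 1$, and $1-\pi_T$ decays exponentially in $T$.

\begin{prop}
\label{resid}
Divide $[0,n]$ into consecutive intervals, called blocks. There is a
residual system $\phi$ such that
\[
\#(\phi,\Om_\la^{\la+\nu})\geq[x^\nu]R_T
\]
whenever the windows of $(\la,\la+\nu)$ are contained in $k$ different
blocks.
\end{prop}
\begin{proof}
Number the blocks $\beta=1,2,\ldots$ from left to right. Choose a
positive integer $v(\beta,\beta')$ for each pair $\beta\geq\beta'$, so
that $v$ is strictly increasing for the lexicographic order. Set
\begin{align*}
g_j&:=\sum_\beta\tau^{-\beta}\prod_{l=1}^{d-2}L'_{j,\beta,l}, \\
h_j&:=\sum_{{\bf b}=(b_1\geq\cdots\geq b_d)}t^{-j\,v(b_{d-1},b_d)}
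\prod_{l=1}^dL_{j,{\bf b},l}.
\end{align*}
Here ${\bf b}$ runs over sequences of blocks, and $L'_{j,\beta,l}$ and
$L_{j,{\bf b},l}$ are real linear forms in the coordinates of the blocks
$\beta$ and $b_l$, respectively. We choose them so that in each block,
these forms and the coordinate functions are together in linear general
position.

Suppose that $|\nu|=TN-M$ and that the windows lie in the blocks
$\beta_1>\cdots>\beta_k$. Use the description (\ref{split}), with the
first nonzero coordinate of each $w_i$ equal to $1$. Then
\[
g_j|_\La=\tau^{-\beta_1}\bigl(G_j\,y_1^{d-2}+O(\tau)\bigr),
\]
where $G_j$ is a product of $d-2$ linear forms in $w_1$. Up to a power of
$t$, the coefficient of $y_{\iota_1}\cdots y_{\iota_d}$ in $h_j|_\La$ is
a product $H_{j\iota}$ of linear forms in
$w_{\iota_1},\ldots,w_{\iota_d}$. We absorb the factor $\tau^{-\beta_1}$
into $u$. As $\tau$ may be chosen after $t$, it suffices to find the
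solutions when $\tau=0$. If $u_c$ denotes the coefficient of $y_iy_{i'}$
in $u$, for $c=(i,i')$, the equations are then
\begin{align}
t^{-jv_c}H_{jc}+G_ju_c&=0 \quad \text{for $(j,c)$ in the grid},
\label{grid} \\
H_{j\iota}&=0 \quad \text{for $(j,\iota)$ not in the grid}. \notag
\end{align}
The integers $v_c:=v(\beta_i,\beta_{i'})$ satisfy $v_1>\cdots>v_M>0$.

Fix a staircase $\sigma$ which ends at $(J,M)$. For $j<J$, suppose that
it steps from $(j,c_j)$ to $(j+1,c_j)$. Define
\[
\Gamma_j:=v_{c_j}+\cdots+v_{c_{J-1}}>0 \ \text{ for } j<J, \qquad
\Gamma_j:=0 \ \text{ for } j\geq J.
\]
For fixed $c$, the function $j\mapsto\Gamma_j+jv_c$ increases from $j$ to
$j+1$ by $v_c-v_{c_j}$ if $j<J$, and by $v_c$ if $j\geq J$. The number
$v_c-v_{c_j}$ has the sign of $c_j-c$. Hence this function attains its
minimum exactly at those $j$ for which $(j,c)\in\sigma$. Denote the
minimum by $-U_c$, so that
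\[
\epsilon_{jc}:=\Gamma_j+U_c+jv_c\geq 0,
\]
with equality if and only if $(j,c)\in\sigma$.

Substitute $u_c=t^{U_c}u'_c$. For $j<J$, add an unknown $\eta_j$ and the
equation $G_j=t^{\Gamma_j}\eta_j$. For $j\geq J$, let $\eta_j$ stand for
$G_j$. Then (\ref{grid}) becomes
$H_{jc}+t^{\epsilon_{jc}}\eta_ju'_c=0$, and at $t=0$ the whole system
reduces to
\begin{gather}
G_j=0 \ \text{ for } j<J, \qquad H_{j\iota}=0 \ \text{ for }
(j,\iota)\notin\sigma, \label{first} \\
H_{jc}+\eta_ju'_c=0 \ \text{ for } (j,c)\in\sigma. \label{second}
\end{gather}

The $TN-M$ equations (\ref{first}) involve only $w_1,\ldots,w_k$, and
each is a product of linear forms. Choose one factor from each, so that
$\nu_i$ of the chosen factors involve $w_i$. By general position, this
determines a real simple solution of (\ref{first}) in
$\Om_\la^{\la+\nu}$, at which none of the other factors of the $G_j$ and
$H_{j\iota}$ vanish. In particular, $\eta_J\neq 0$ and $H_{jc}\neq 0$ for
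$(j,c)\in\sigma$. If we follow $\sigma$ backwards from $(J,M)$, each
equation (\ref{second}) determines one new unknown, linearly and with a
nonzero value. We obtain a real simple solution of the limiting system,
and it deforms.

The number of choices of factors is the coefficient of $x^\nu$ in the
summand of $R_T$ indexed by $\sigma$. Along the deformed solution, $G_j$
has order $\Gamma_j$ in $t$. These orders determine $\sigma$, so all of
the solutions are different for small $t$.
\end{proof}

\begin{example}
For lines on cubics we have $k=2$, $d=3$, $M=3$, and $N=4$. When $T=1$
there is one staircase, and $R_1=3x_2$. Formula (\ref{piT}) gives
$\pi_1=8/27$, $\pi_2=16/27$, and $\pi_3=64/81$. We will see that $\pi_T$
is the asymptotic proportion of solutions which we keep when we trade
$T$ equations for a quadric.
\end{example}

\section{Estimates for Schur coefficients}
\label{est}

From now on, $C$ and $c$ denote positive constants which depend only on
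$k$ and $D$, and may change from line to line. Put
\[
\kappa:=\binom{k}{2}, \qquad \gamma:=\kappa+\frac{k-1}{2}, \qquad
\Delta:=\prod_{i<j}(x_i-x_j),
\]
and let $\dim\la:=s_\la(\one)$. Weyl's dimension formula gives
\begin{equation}
\label{weyl}
1\leq\dim\la\leq\gap(\la)\,\wid(\la)^{\kappa-1}\leq\wid(\la)^\kappa.
\end{equation}

\subsection{}
The first estimates are of a standard kind in the study of
multiplicities in tensor powers (cf.\ \cite{B2}). Integrals are taken
over the torus $x_j=e^{\sqrt{-1}\,\theta_j}$, with Haar measure of total
mass $1$. We write $\langle\ ,\ \rangle$ and $\|\ \|$ for the $L^2$ inner
product and norm, for which the monomials are orthonormal. Let
$|\theta|$ be the distance from $\theta$ to the diagonal circle in
$\R^k/2\pi\Z^k$.

If $F$ and $F'$ are homogeneous polynomials of degree $K$ with
nonnegative coefficients and $F(\one)=F'(\one)$, then on the torus we have
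\begin{equation}
\label{diff}
|F-F'|\leq 2K\,F(\one)\,|\theta|.
\end{equation}
Indeed, by homogeneity we may assume that $|\theta_j|\leq|\theta|$ for
all $j$, and then every monomial of degree $K$ is within $K|\theta|$ of
$1$.

\begin{lemma}
\label{laplace}
Let $\Phi=\sum_\la a(\la)s_\la$ be a product of $s\geq 1$ factors taken
from $P_1,\ldots,P_D$.

\medskip
\noindent
{\em (a)} For $i\in\{1,2\}$ and $b\in\{0,1,2\}$, we have
\[
\int|\theta|^b\,|\Delta|^2\,|\Phi|^i\leq C\,\Phi(\one)^i\,s^{-\gamma-b/2}.
\]

\noindent
{\em (b)} For every $\la$, we have $a(\la)\leq
C\,\Phi(\one)\,s^{-\gamma}\dim\la$.

\medskip
\noindent
{\em (c)} If $\deg\Phi=|\la_0|$ and $s\geq C$, then $a(\la_0)\geq
c\,\Phi(\one)\,s^{-\gamma}$.
\end{lemma}
\begin{proof}
On the torus, $|P_1|^2=k^2-\sum_{i<j}|x_i-x_j|^2$. For $d\geq 2$ and
$i\neq j$, the polynomial $P_d$ has the factor $(d-1)x_i+x_j$, whose
squared modulus is $d^2-(d-1)|x_i-x_j|^2$. It follows that
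\begin{equation}
\label{gauss}
|\Phi|\leq\Phi(\one)\,e^{-cs|\theta|^2}.
\end{equation}
We also have $|\Delta|\leq C|\theta|^\kappa$, and the diagonal circle has
codimension $k-1$. This proves (a). Part (b) follows from (a), the
inequality $|s_\la|\leq\dim\la$, and the orthogonality formula
\begin{equation}
\label{orth}
a(\la)=\frac{1}{k!}\int|\Delta|^2\,\Phi\,\overline{s_\la}.
\end{equation}

For (c), note that $s_{\la_0}=(x_1\cdots x_k)^{n-r}$, and that the
integrand in (\ref{orth}) is invariant under the diagonal circle. Near
this circle we may therefore restrict to $\sum_j\theta_j=0$. On this
hyperplane, symmetry and (\ref{gauss}) give
\[
\log\bigl(P_d/P_d(\one)\bigr)=-c_d|\theta|^2+O(|\theta|^3), \qquad
c_d>0.
\]
For large $s$ and $|\theta|\leq s^{-2/5}$, the real part of
$\Phi\,\overline{s_{\la_0}}$ is thus at least
$\frac{1}{2}\Phi(\one)e^{-Cs|\theta|^2}$. Since $|\Delta|^2\geq
c\prod_{i<j}(\theta_i-\theta_j)^2$ there, this region contributes at
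least $c\,\Phi(\one)s^{-\gamma}$. By (\ref{gauss}), the rest of the torus
contributes at most $C\,\Phi(\one)e^{-cs^{1/5}}$ in absolute value.
\end{proof}

\subsection{}
\label{walk}
Fix a sequence of types $d(1),\ldots,d(L)$ in $[1,D]$, and let
$\Phi_j:=P_{d(1)}\cdots P_{d(j)}$. The {\em weight} of a chain of
partitions $\emptyset=\la^0\subset\cdots\subset\la^L$ is
$\prod_jm_{d(j)}(\la^{j-1},\la^j)$. Here we do not require that
$\la^L\subset\la_0$. Following Biane \cite{B1}, consider the Markov chain
whose $j$-th step goes from $\la$ to $\mu$ with probability
\begin{equation}
\label{trans}
\frac{m_{d(j)}(\la,\mu)\,\dim\mu}{P_{d(j)}(\one)\,\dim\la}.
\end{equation}
The probability of a chain of partitions is its weight times
$\dim(\la^L)/\Phi_L(\one)$.

Set $\ep:=1/(10D)$. We say that a partition $\la$ is {\em $j$-separated}
if
\[
\gap(\la)\geq j^{1/2-\ep} \quad \text{and} \quad
\wid(\la)\leq j^{1/2+\ep}.
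\]

\begin{lemma}
\label{separate}
For any $m\geq 1$, with probability at least $1-Cm^{-\ep/3}$ the
partition $\la^j$ is $j$-separated for all $j\in[m,L]$.
\end{lemma}
\begin{proof}
We may assume that $m$ is large. Let $\eta:=\ep/(3k^2)$ and write
$\Phi_j=\sum_\la a_j(\la)s_\la$. The polynomial $\Phi_j$ is a product of
at most $Cj$ linear forms with nonnegative coefficients. Hence
$[x^\nu]\Phi_j/\Phi_j(\one)$ is the law of a sum of at most $Cj$
independent random unit vectors, and by symmetry the mean of this sum
lies on the diagonal. We have $a_j(\la)\leq[x^\la]\Phi_j$, and
$\dim\la\leq Cj^\kappa$ whenever $a_j(\la)\neq 0$. Hoeffding's inequality
therefore gives
\begin{equation}
\label{tail}
\Pr\bigl(\wid(\la^j)>j^{1/2+\eta}\bigr)\leq Cj^\kappa e^{-cj^{2\eta}}.
\end{equation}

There are at most $Cj^{(k-1)(1/2+\eta)}$ partitions of a given size with
$\wid(\la)\leq j^{1/2+\eta}$. From Lemma \ref{laplace}(b), (\ref{weyl}),
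and (\ref{tail}), we deduce that
\[
{\mathbb E}\Bigl(\frac{1}{\dim\la^j}\Bigr)=
\sum_\la\frac{a_j(\la)}{\Phi_j(\one)}\leq
Cj^{(\kappa+k-1)(1/2+\eta)-\gamma}\leq Cj^{-\kappa/2+k^2\eta}.
\]
By (\ref{LR}) we have $\sum_\mu m_d(\la,\mu)\leq P_d(\one)$. In view of
(\ref{trans}), this says that $1/\dim\la^j$ is a positive
supermartingale. The maximal inequality now shows that for each $i$,
\begin{equation}
\label{maximal}
\Pr\bigl(\dim\la^j\leq i^{\kappa/2-2k^2\eta} \text{ for some } j\geq
i\bigr)\leq C\,i^{-k^2\eta}=C\,i^{-\ep/3}.
\end{equation}

Discard the events (\ref{tail}) for all $j\geq m$, and the events
(\ref{maximal}) for $i=m,2m,4m,\ldots$. Their total probability is at
most $Cm^{-\ep/3}$. In the remaining event, given $j\geq m$, choose one
of these $i$ with $i\leq j<2i$. Then (\ref{weyl}) gives
\[
\gap(\la^j)\geq c\,j^{\kappa/2-2k^2\eta-(\kappa-1)(1/2+\eta)}\geq
j^{1/2-\ep},
\]
because $2k^2+\kappa-1<3k^2$ and $m$ is large.
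\end{proof}

\section{The proof of Theorem \ref{mainthm}}
\label{pf}

The upper bound is clear. The problem consists of $s:=\ell+e$ conditions
with types in $[1,D]$. Let $\Phi:=P_1^eP_{d_1}\cdots P_{d_\ell}$, so that
$\cN_\C$ is the coefficient of $s_{\la_0}$ in $\Phi$. By enlarging the
constant in the theorem, we may assume that $n$ is large, and then
$s\geq cn$. According to Lemma \ref{laplace}(c), we have
\begin{equation}
\label{lower}
\cN_\C\geq c\,\Phi(\one)\,s^{-\gamma}.
\end{equation}

\subsection{The arrangement of the conditions}

Set $m:=\lfloor s^{1/8}\rfloor$ and $T:=\lceil\log^2s\rceil$. Some type
$d$ occurs at least $s/D$ times, and $s/D\geq 2mT$.

If $d\geq 3$, we set aside $2m$ groups of $T$ conditions of type $d$.
Using Lemma \ref{trade}, we replace each group by a quadric and a
residual system. In this case we put
\[
q:=P_2, \qquad R:=R_T^{2m}, \qquad F:=P_d^{2mT}, \qquad
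\pi:=\pi_T^{2m}.
\]
If $d\leq 2$, we set aside $2m$ conditions of type $d$ and make no
replacement. In this case we put $q:=P_d$, $R:=1$, $F:=q^{2m}$, and
$\pi:=1$. In both cases, (\ref{piT}) shows that
\begin{equation}
\label{data}
\begin{gathered}
\deg(q^{2m}R)=\deg F=:K\leq Cs^{1/8}\log^2s, \\
q(\one)^{2m}R(\one)=\pi F(\one), \qquad 1-C/s\leq\pi\leq 1.
\end{gathered}
\end{equation}

Divide the remaining conditions into two nearly equal halves, and let
$A_0$ and $B_0$ be the products of their classes. Then $\Phi=FA_0B_0$,
and each half has at least $s/3$ members. The {\em left sequence}
consists of $m$ conditions of class $q$, followed by the first half. The
{\em right sequence} consists of the other $m$ conditions of class $q$,
followed by the second half. Write
\[
A:=q^mA_0=\sum_\la a(\la)s_\la \quad \text{and} \quad
B:=q^mB_0=\sum_\la b(\la)s_\la,
\]
and observe that $R(\one)A(\one)B(\one)=\pi\,\Phi(\one)\leq\Phi(\one)$.

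We apply \S \ref{walk} to each of the two sequences. A chain for the
right sequence is {\em good} if $\la^j$ is $j$-separated for all $j\geq
m$. For the left sequence we impose one more requirement. Divide $[0,n]$
into blocks by cutting along a residue class modulo $\lfloor
s^{1/4}\rfloor$. We require that for the last partition $\la$ of the
chain, each interval $[p_i,p_i+K]$ is not cut. Since $\la$ is
$j$-separated for some $j\geq s/3$, these $k$ intervals then lie between
different pairs of consecutive cuts. By averaging, we can choose the
residue class so that the extra requirement fails with probability at
most $CKs^{-1/4}$.

By Lemma \ref{separate}, a chain for either sequence is good with
probability at least $1-Cs^{-\ep/24}$. Let $a'(\la)\leq a(\la)$ and
$b'(\la)\leq b(\la)$ be the total weights of the good chains which end
at $\la$.

\subsection{The real solutions}

We claim that
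\begin{equation}
\label{count}
\cN_\R\ \geq\ \Sigma:=\sum_{\la,\nu}a'(\la)\cdot[x^\nu]R\cdot
b'\bigl((\la+\nu)^\vee\bigr).
\end{equation}
Here $b'(\mu)=0$ if $\mu$ has a negative part. In a nonzero term,
$\la+\nu$ is therefore a partition contained in $\la_0$, and so are all
the partitions in the two chains.

For each condition of type at most $2$ in the left sequence, including
the first $m$, we use Proposition \ref{easy}. For any other condition, in
position $j+1>m$, we use Proposition \ref{forms} with $\rho:=\lceil
j^{2\ep}\rceil+1$. Since $1/2-\ep>4D\ep$ and $m$ is large, every
$j$-separated partition satisfies (\ref{hyp}). We make the same choices
for the right sequence, and then translate them by the reversal. For the
residual systems, we use Proposition \ref{resid} with the above blocks.

Now apply Lemma \ref{chains} to the left sequence, followed by the
residual systems, followed by the right sequence in reverse order. Keep
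only the chains which begin with a good chain for the left sequence, and
end with the complements of a good chain for the right sequence. If the
first of these ends at $\la$, then the $i$-th window of every residual
step lies in $[p_i,p_i+K]$, so Proposition \ref{resid} applies to it.
The three propositions show that these chains contribute at least
$\Sigma$ real simple solutions.

By Lemma \ref{trade}, the original problem has a real instance with at
least $\Sigma$ real simple solutions. This property holds on an open set
of real instances, which is Zariski dense. It therefore holds for an
instance whose scheme of solutions is finite and reduced, and
(\ref{count}) follows.

\subsection{Comparison with the complex count}

Define the Laurent polynomials
\begin{gather*}
\alpha:=\sum_\la a(\la)\,x^{\la+\delta}, \qquad
\beta:=\sum_\mu b(\mu)\,x^{\mu^\vee+\delta}, \\
\Psi:=\Delta\cdot s_{\la_0}\cdot B(x_1^{-1},\ldots,x_k^{-1}).
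\end{gather*}
Define $\alpha'$ and $\beta'$ in the same way, using $a'$ and $b'$. The
antisymmetrizations of $\alpha$ and $\beta$ are $\Delta A$ and $\Psi$,
respectively, and $\beta$ is the part of $\Psi$ whose exponents are
strictly decreasing. We have $\Sigma=\langle R\alpha',\beta'\rangle$.

Lemma \ref{laplace}(a) gives
\[
\|\alpha'\|\leq\|\alpha\|\leq CA(\one)s^{-\gamma/2} \quad \text{and}
\quad \|\Psi\|\leq CB(\one)s^{-\gamma/2}.
\]
The sum $\sum_\la(a(\la)-a'(\la))\dim\la$ equals $A(\one)$ times the
probability that a chain for the left sequence is not good. Hence Lemma
\ref{laplace}(b) gives
\[
\|\alpha-\alpha'\|^2\leq\sum_\la a(\la)\bigl(a(\la)-a'(\la)\bigr)\leq
CA(\one)^2s^{-\gamma-\ep/24}.
\]
Similarly, $\|\beta-\beta'\|^2\leq CB(\one)^2s^{-\gamma-\ep/24}$. All the
exponents in $R\alpha'$ are strictly decreasing, so $\langle
R\alpha',\beta\rangle=\langle R\alpha',\Psi\rangle$. Since $|R|\leq
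R(\one)$ on the torus, the Cauchy-Schwarz inequality yields
\begin{equation}
\label{step1}
\begin{aligned}
|\Sigma-\langle R\alpha,\Psi\rangle|&\leq
R(\one)\bigl(\|\alpha'\|\,\|\beta-\beta'\|+
\|\alpha-\alpha'\|\,\|\Psi\|\bigr) \\
&\leq C\,\Phi(\one)\,s^{-\gamma-\ep/48}.
\end{aligned}
\end{equation}

We next replace $R$ by the symmetric polynomial
$R':=R(\one)(P_1/k)^{\deg R}$. By (\ref{diff}) and Lemma
\ref{laplace}(a), we have
\begin{equation}
\label{step2}
|\langle(R-R')\alpha,\Psi\rangle|\leq
2KR(\one)\,\|\alpha\|\cdot\bigl\|\,|\theta|\,\Psi\bigr\|\leq
CK\,\Phi(\one)\,s^{-\gamma-1/2}.
\end{equation}
As $R'$ is symmetric and $\Psi$ is antisymmetric,
\[
\langle R'\alpha,\Psi\rangle=\frac{1}{k!}\,\langle R'\Delta
A,\Psi\rangle=\frac{1}{k!}\int|\Delta|^2\,q^{2m}R'A_0B_0\,
\overline{s_{\la_0}}.
\]
By (\ref{orth}), the same integral with $\pi F$ in place of $q^{2m}R'$
equals $\pi\,\cN_\C$. According to (\ref{data}), we may apply
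(\ref{diff}) to these two polynomials. Lemma \ref{laplace}(a) for the
product $A_0B_0$ then gives
\begin{equation}
\label{step3}
|\langle R'\alpha,\Psi\rangle-\pi\,\cN_\C|\leq
CK\,\Phi(\one)\,s^{-\gamma-1/2}.
\end{equation}

Combining (\ref{lower})--(\ref{step3}), we conclude that
\[
\frac{\cN_\R}{\cN_\C}\ \geq\ \pi-Cs^{-\ep/48}-CKs^{-1/2}\ \geq\
1-Cs^{-1/(480D)}.
\]
Since $s\geq cn$, this proves Theorem \ref{mainthm}. Part (a) of
Corollary \ref{maincor} is the case $e=0$. Part (b) is the case $\ell=1$,
because each condition of type $1$ is a hyperplane section of $G$ in its
Pl\"ucker embedding.

\begin{thebibliography}{BLLP}

\bibitem[ABM]{ABM} R. Ait El Manssour, M. Belotti, and C. Meroni :
{\em Real lines on random cubic surfaces}, arXiv:1910.07326.

\bibitem[BLLP]{BLLP} S. Basu, A. Lerario, E. Lundberg, and C. Peterson :
{\em Random fields and the enumerative geometry of lines on real and
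complex hypersurfaces}, Math. Ann. {\bf 374} (2019), 1773--1810.

\bibitem[B1]{B1} P. Biane :
{\em Quantum random walk on the dual of $SU(n)$}, Probab. Theory Related
Fields {\bf 89} (1991), 117--129.

\bibitem[B2]{B2} P. Biane :
{\em Estimation asymptotique des multiplicit\'es dans les puissances
tensorielles d'un ${\mathfrak g}$-module}, C. R. Acad. Sci. Paris S\'er.
I Math. {\bf 316} (1993), 849--852.

\bibitem[DM1]{DM1} O. Debarre and L. Manivel :
{\em Sur la vari\'et\'e des espaces lin\'eaires contenus dans une
intersection compl\`ete}, Math. Ann. {\bf 312} (1998), 549--574.

\bibitem[DM2]{DM2} O. Debarre and L. Manivel :
{\em Sur les intersections compl\`etes r\'eelles}, C. R. Acad. Sci. Paris
S\'er. I Math. {\bf 331} (2000), 887--892.

\bibitem[FK1]{FK1} S. Finashin and V. Kharlamov :
{\em Abundance of real lines on real projective hypersurfaces},
Int. Math. Res. Not. (2013), 3639--3646.

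\bibitem[FK2]{FK2} S. Finashin and V. Kharlamov :
{\em Abundance of $3$-planes on real projective hypersurfaces},
Arnold Math. J. {\bf 1} (2015), 171--199.

\bibitem[F]{F} W. Fulton :
{\em Introduction to intersection theory in algebraic geometry},
CBMS Regional Conf. Ser. in Math. {\bf 54}, Amer. Math. Soc.,
Providence, 1984.

\bibitem[GKZ]{GKZ} I. M. Gelfand, M. M. Kapranov, and A. V. Zelevinsky :
{\em Discriminants, resultants, and multidimensional determinants},
Birkh\"auser, Boston, 1994.

\bibitem[HK]{HK} S. Hashimoto and B. Kadets :
{\em $38406501359372282063949$ and all that: monodromy of Fano
problems}, Int. Math. Res. Not. (2022), 3349--3370.

\bibitem[Ka]{Ka} S. Katz :
{\em Degenerations of quintic threefolds and their lines},
Duke Math. J. {\bf 50} (1983), 1127--1135.

\bibitem[KL]{KL} D. Kazhdan and G. Lusztig :
{\em Representations of Coxeter groups and Hecke algebras},
Invent. Math. {\bf 53} (1979), 165--184.

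\bibitem[M]{M} I. G. Macdonald :
{\em Symmetric functions and Hall polynomials}, 2nd ed.,
Oxford Univ. Press, 1995.

\bibitem[MTV]{MTV} E. Mukhin, V. Tarasov, and A. Varchenko :
{\em Schubert calculus and representations of the general linear group},
J. Amer. Math. Soc. {\bf 22} (2009), 909--940.

\bibitem[OT]{OT} C. Okonek and A. Teleman :
{\em Intrinsic signs and lower bounds in real algebraic geometry},
J. reine angew. Math. {\bf 688} (2014), 219--241.

\bibitem[Q]{Q} {\em Lines on real quintic threefolds}, preprint (2026),
arXiv:2612.35222.

\bibitem[So1]{So1} F. Sottile :
{\em The special Schubert calculus is real}, Electron. Res. Announc.
Amer. Math. Soc. {\bf 5} (1999), 35--39.

\bibitem[So2]{So2} F. Sottile :
{\em Enumerative real algebraic geometry}, Algorithmic and quantitative
real algebraic geometry, DIMACS Ser. Discrete Math. Theoret. Comput.
Sci. {\bf 60}, Amer. Math. Soc., Providence, 2003, 139--179.

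\bibitem[St]{St} B. Sturmfels :
{\em On the number of real roots of a sparse polynomial system},
Hamiltonian and gradient flows, algorithms and control, Fields Inst.
Commun. {\bf 3}, Amer. Math. Soc., Providence, 1994, 137--143.

\bibitem[V]{V} R. Vakil :
{\em Schubert induction}, Ann. of Math. (2) {\bf 164} (2006), 489--512.

\bibitem[W]{W} X. Wu :
{\em Chern classes and degenerations of hypersurfaces and their lines},
Duke Math. J. {\bf 67} (1992), 633--652.

\end{thebibliography}
\end{document}
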